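\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\title{A conjecture of Makar-Limanov on free subalgebras of skew fields, and reduction modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Def}{\operatorname{def}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\RR}{\mathcal R}
\newcommand{\ov}{\overline}

\begin{document}


\begin{abstract}
In {\em On free subobjects of skew fields} (1984) Leonid Makar-Limanov
proposed the following.

(MC) A skew field which is finitely generated and infinite-dimensional
over its center contains a free algebra on two generators.

A countable counterexample appeared in 2026. We prove MC, with the
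group algebra of a free group in place of the free algebra, for all
skew subfields of the skew field of fractions of a $p$-adically
separated Ore domain of characteristic zero whose reduction modulo a
prime $p \geq 11$ is a finitely generated PI domain. It follows that MC
holds for all skew subfields of the skew fields of Weyl algebras,
enveloping algebras and other filtered quantizations, quantum affine
spaces, and three-dimensional Sklyanin algebras, over every field of
characteristic zero, countable or not.
\end{abstract}

\maketitle

An Ore domain $A$ has a skew field of fractions $Q(A)$, and $Q(A)$ can
be far larger than $A$. The first Weyl algebra has quadratic growth,
but in characteristic zero its skew field of fractions contains a free
algebra of rank two [M1]. This led to the conjecture MC in [M2]. Let
$\Phi$ be the free group of rank two and let $Z(D)$ be the center of a
skew field $D$. We say that $D$ {\em contains a free group algebra} if
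two non-zero elements of $D$ and their inverses generate a copy of
$Z(D)[\Phi]$. This is the strong form of the conclusion of MC, since it
provides both a free subalgebra and a free subgroup.

Free subalgebras have been found in the skew fields of enveloping
algebras in characteristic zero ([MM], [L]; see [S] for free group
algebras) and of Ore extensions of fields ([BR1], [BG]). There is also
a general theorem of Bell and Rogalski [BR2]. It says that if $A$ is a
countably generated Noetherian domain over an {\em uncountable}
algebraically closed field of characteristic zero, then $Q(A)$ contains
a free algebra unless it is left algebraic over all its maximal
subfields. When the center is uncountable, a free algebra yields a free
group algebra [GS].

Countable ground fields are a different matter. Over them an algebra
may acquire a free subalgebra only after an extension of scalars [Sm].
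Moreover, MC implies a positive answer to the Kurosh problem for skew
fields (see [BB]), and the recent preprint [O] gives a countable
counterexample to the latter. So MC needs a hypothesis, and the question
is whether it survives for the skew fields which occur in algebra and
geometry when they are defined over $\Q$. The earlier results for
countable fields rely on elements which satisfy a special relation. As
far as we know, it was open even whether any two non-commuting elements
of a Weyl skew field over $\Q$ generate a skew field which contains a
free algebra.

Theorem 1 below supplies such a hypothesis: it is enough that $A$ has
one good reduction modulo a prime which satisfies a polynomial
identity (is PI). The conclusion holds for every skew subfield of
$Q(A)$. Theorems 2 and 3 verify the hypothesis for the classical
examples. We prove nothing about skew fields of positive
characteristic.

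The notion of defect comes from Makar-Limanov's paper [M3] on endomorphisms of
Weyl algebras in characteristic $p$, where these algebras are finite
over their centers. That paper uses two devices. One is the {\em
defect} of a pair of elements, which compares their commutator with
their product, and which is driven to an extreme value by correcting
the pair. The other is the shortening of a minimal linear relation. We
apply similar devices to a lift to characteristic zero, where the prime $p$ takes
over the role of a generic central parameter. For a valuation $v$ the
defect is
$$\Def(a,b) = v([a,b]) - v(ab).$$

Several other ideas are borrowed. Shortening a relation between
iterated inverses goes back to [M1] and [BR1]. The Poisson bracket
obtained by dividing commutators by $p$ is used in [BK]. Our
localizations are forms of algebraic microlocalization [AVV], and
$p$-adic completions of enveloping algebras are studied in [AW]. The
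standard facts on Noetherian and PI rings can be found in [MR].

We begin with two lemmas which have nothing to do with $p$. The first
is known ([MM], [GS]) and allows us to work over $\Q$.

\noindent\textbf{Lemma on center.} If a skew field $D$ contains
$\Q[\Phi]$, then $\Phi$ is linearly independent over $Z(D)$.

\noindent\textbf{Proof.} Otherwise $\sum_{i=1}^n z_if_i = 0$, where
the $z_i \in Z(D)$ are linearly independent over $\Q$,
$f_i \in \Q[\Phi]$, and $f_n \neq 0$. Take $n$ as small as possible.
For $g \in \Phi$ we have $\sum_{i<n} z_i(f_igf_n - f_ngf_i) = 0$, so
$f_igf_n = f_ngf_i$ for all $i$. Choose $g$ so that the products $ugu'$,
with $u, u'$ in the union of the supports of the $f_i$, are pairwise
different. This excludes only finitely many cosets of cyclic subgroups,
which do not cover $\Phi$. We get $f_i \otimes f_n = f_n \otimes f_i$,
so every $f_i$ is a rational multiple of $f_n$. Hence the $z_i$ are
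dependent, a contradiction. $\Box$

\noindent\textbf{Lemma on independence.} Let $\RR$ be a
$\Q$-subalgebra of some ring, and let $b_1, \ldots, b_8 \in \RR$ be
invertible in that ring. Suppose that
\begin{enumerate}
\item each $\RR b_i$ is a maximal left ideal of $\RR$;
\item if $i \neq l$, $c \in \RR$, and $b_ic \in \RR b_l$, then
$c \in \RR b_l$;
\item $b_l \notin b_i\RR + \RR b_m$ if $i, l, m$ are pairwise
different.
\end{enumerate}
Then $g = b_1^{-1}b_2b_3^{-1}b_4$, $h = b_5^{-1}b_6b_7^{-1}b_8$ and
their inverses generate a copy of $\Q[\Phi]$.

\noindent\textbf{Proof.} Split the indices into the pairs
$\{1,2\}, \ldots, \{7,8\}$ and let $i'$ be the partner of $i$. Consider
the sequences $I = (i_1, \ldots, i_n)$ in which neighbors belong to
different pairs. Put
$$W_I = b_{i_1}^{-1}b_{i_1'} \cdots b_{i_n}^{-1}b_{i_n'}, \qquad
W_\emptyset = 1, \qquad I^- = (i_2, \ldots, i_n).$$
Different reduced words in $g^{\pm1}, h^{\pm1}$ correspond to different
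sequences, so it suffices to show that the $W_I$ are linearly
independent over $\Q$.

Call a relation $\sum c_IW_I = 0$ with $c_I \in \RR$ {\em reduced} if
for each $I \neq \emptyset$ either $c_I = 0$ or
$c_I \notin \RR b_{i_1}$. A term $rb_{i_1}W_I$ can be {\em moved down},
i.e. replaced by $rb_{i_1'}W_{I^-}$. By doing this for the longest
sequences first we can reduce any relation. A non-zero relation with
rational coefficients is already reduced.

Suppose that non-zero reduced relations exist. Choose one for which the
maximal length $n$ of a sequence is smallest, and then the number of
terms of length $n$ is smallest. Clearly $n \geq 1$. Let $I$ be a
sequence of length $n$ which occurs, and let $i = i_1$. By (1) there is
an $r \in \RR$ with $rc_I \in 1 + \RR b_i$. After multiplying by $r$,
moving the multiple of $b_iW_I$ down, and reducing, we may assume that
$c_I = 1$.

Now multiply by $b_i$ and move $b_iW_I$ down. The new relation has
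fewer terms of length $n$, so its reduction is the zero relation.
Therefore $b_ic_J \in \RR b_{j_1}$ for every other
$J = (j_1, \ldots, j_n)$ which occurs. By (2) this forces $j_1 = i$,
and hence $J^- \neq I^-$. So, when all terms of length $n$ have been
moved down, the coefficient of $W_{I^-}$ is $b_{i'} + b_ic_{I^-}$. It
must be zero if $n = 1$, and it must lie in $\RR b_{i_2}$ if $n > 1$.
Both possibilities contradict (3). $\Box$

\textit{In the rest of the paper $p \geq 11$ is a prime.}

The elements $b_i$ will be eight lines in general position in a small
$p$-adic disc. Call a local ring $\Omega$ with maximal ideal $\m$ a
{\em chart} if
\begin{itemize}
\item $\Omega$ is $\m$-adically complete, $p$ is not a zero divisor,
and $\Omega/p\Omega \cong \F_q[[x_1, \ldots, x_d]]$;
\item for some $j \geq 1$ all commutators lie in $p^j\Omega$, and some
commutator is $p^j$ times a unit.
\end{itemize}
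We use the same letters $x_l$ for lifts of the variables to $\Omega$.
Let $\{a,b\} \in \F_q$ be the class of $p^{-j}[a,b]$ modulo $\m$. Every
derivation of $\Omega/p\Omega$ vanishes on $\F_q$, so this bracket
gives a non-zero alternating bilinear form on $\m/(\m^2 + p\Omega)$.
After a linear change of variables we may, and do, assume that
$$\{x_1, x_2\} = \omega \neq 0, \qquad \{x_1, x_l\} = \{x_2, x_l\} = 0
\quad (l \geq 3).$$

Give $p$ the weight 3 and the $x_l$ the weight 1. That is, put
$\Omega_\nu = \sum_{3a + n \geq \nu} p^a\m^n$ and
$w(c) = \sup\{\nu : c \in \Omega_\nu\}$. This filtration defines the
$\m$-adic topology. The weights are chosen so that the defect stays
positive.

\noindent\textbf{Lemma on basis.} The graded ring $\gr \Omega$ is the
commutative polynomial ring $\F_q[P, X_1, \ldots, X_d]$, where $P$ and
$X_l$ are the leading forms of $p$ and $x_l$.

\noindent\textbf{Proof.} The ring $\gr\Omega$ is generated by $\F_q$,
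$P$, and the $X_l$. These commute because all commutators lie in
$p\Omega \subset \Omega_3$. Choose a set $\Sigma \ni 0$ of lifts to
$\Omega$ of the constants $\F_q \subset \Omega/p\Omega$. By successive
approximation every element of $\Omega_\nu$ is the sum of a series
$$\sum \sigma_{a,\alpha}\, p^ax_1^{\alpha_1} \cdots x_d^{\alpha_d},
\qquad \sigma_{a,\alpha} \in \Sigma, \quad 3a + |\alpha| \geq \nu.$$
The sum determines the coefficients: reduce modulo $p$ to find those
with $a = 0$, subtract these terms, divide by $p$, and repeat. Hence a
non-trivial combination of monomials of weight $\nu$ is not in
$\Omega_{\nu+1}$. $\Box$

It follows that $\Omega$ is a Noetherian domain and that $w$ is a
valuation for which $\Def(a,b) \geq 1$ for all non-zero $a, b$. Let $K$
be the completion of $Q(\Omega)$ with respect to $w$. For $c \in K$ we
write $\ov c$ for the leading form of $c$. Let $S$ be the set of
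non-zero $s \in \Omega$ with $\ov s \in \F_q[P, X_3, \ldots, X_d]$. Let
$\Gamma$ be the ring obtained from $\F_q[P, X_3, \ldots, X_d]$ by
inverting all non-zero homogeneous elements. Denote by $R$ the closure
in $K$ of the set of fractions $s^{-1}c$ with $s \in S$,
$c \in \Omega$.

\noindent\textbf{Lemma on fractions.} $R$ is a $\Q$-subalgebra of $K$
and $\gr R = \Gamma[X_1, X_2]$. A non-zero element of $R$ whose leading
form is in $\Gamma$ is invertible in $R$.

\noindent\textbf{Proof.} By iterating
$cs^{-1} = s^{-1}c + s^{-1}[s,c]s^{-1}$ we get
$$cs^{-1} = \sum_{r<n} s^{-r-1}\ad_s^r(c) + s^{-n}\ad_s^n(c)s^{-1}.$$
Since the defect is at least 1, the value of the last term is at least
$w(c) - w(s) + n$. So $cs^{-1}$ is a limit of fractions $s^{-n}c'$.
Therefore sums and products of fractions are limits of fractions, and
$R$ is a ring. It contains $\Q$ because $p \in S$. Its leading forms are
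those of the fractions, which gives $\gr R$. If $\ov c \in \Gamma$, take
$c' \in R$ with leading form ${\ov c}^{\,-1}$. Then $cc'$ and $c'c$ are
invertible by the geometric series. $\Box$

\noindent\textbf{Lemma on lines.} Let
$\beta_1, \ldots, \beta_8 \in \Omega$ satisfy
$\beta_i \equiv x_1 + ix_2$ modulo $\m^2 + p\Omega$, and let
$i \neq l$. Then

(a) $R\beta_i$ is a maximal left ideal of $R$;

(b) if $c \in R$ and $\beta_ic \in R\beta_l$, then $c \in R\beta_l$;

(c) no element of $1 + \m$ belongs to $\beta_iR + R\beta_l$.

\noindent\textbf{Proof.} The leading forms $L_i = X_1 + iX_2$ of the
$\beta_i$ are pairwise linearly independent, as $p > 7$. We use the
following division step.

$(*)$ If $c \in R \setminus R\beta_i$, then $c + R\beta_i$ contains an
element whose leading form is a non-zero element of $\Gamma[X_2]$.

Indeed, write $\ov c = f + \ov rL_i$ with $f \in \Gamma[X_2]$ and
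subtract $r\beta_i$. If $f = 0$, the value grows and we repeat. If this
never stops, then $c \in R\beta_i$ because $R$ is complete.

(b) Let $\beta_ic = r\beta_l$ and $c \notin R\beta_l$. By $(*)$ we may
assume that $\ov c \in \Gamma[X_2]$. But then $L_l$ does not divide
$L_i\ov c = \ov rL_l$, which is absurd.

(c) Consider $\varepsilon = \beta_ic + r\beta_l$. By $(*)$ we may assume
that $c = 0$ or $\ov c \in \Gamma[X_2]$. As in (b), the leading forms of
the two summands cannot cancel. So $\ov\varepsilon$ lies in the ideal
$(X_1, X_2)$ and is not 1.

(a) Put $\delta = p^{-j}\ad_{\beta_i}$ and $\delta_n = \delta^n/n!$.
These are continuous operators on $R$, we have
$\delta(\Omega) \subset \Omega$, and
$\delta_n(ab) = \sum_r \delta_r(a)\delta_{n-r}(b)$. Modulo $\m$ the
elements $\delta(x_1), \delta(x_2), \delta(x_3), \ldots, \delta(x_d)$
are $-i\omega, \omega, 0, \ldots, 0$. Define $\Gamma$-linear operators
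$\partial_n$ on $\gr R$ by
$$f(X_1 - i\omega T, X_2 + \omega T) = \sum_n \partial_n(f)T^n.$$
Let us show that $\delta_n$ induces $\partial_n$. For $\nu \leq w(c)$
let $[c]_\nu$ be the class of $c$ in the component of degree $\nu$ of
$\gr R$. Call the pair $(c, \nu)$ {\em good} if for all $n \geq 0$
$$w(\delta_nc) \geq \nu - n \qquad \mbox{and} \qquad
[\delta_nc]_{\nu - n} = \partial_n[c]_\nu.$$
Goodness is preserved when we decrease $\nu$, add elements with the
same $\nu$, or pass to a limit. By the Leibniz rule, if $(c, \nu)$ and
$(c', \nu')$ are good, so is $(cc', \nu + \nu')$.

For $n \geq 2$ we have $w(n!) \leq 3(n-1)/(p-1) < n - 1$. Hence
$w(\delta_nc) > 1 - n$ for all $c \in \Omega$ and $n \geq 2$, while
$w(\delta c) \geq 0$. This shows that $(c, 0)$ is good for all
$c \in \Omega$ and that the pairs $(x_l, 1)$ are good. The pair $(p,3)$
is obviously good. Therefore $(c, w(c))$ is good for every non-zero
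$c \in \Omega$. If $s \in S$, then $\partial_r\ov s = 0$ and so
$w(\delta_rs) > w(s) - r$ for $r \geq 1$. The formula
$$\delta_n(s^{-1}) = -s^{-1}\sum_{r=1}^n
\delta_r(s)\delta_{n-r}(s^{-1})$$
gives by induction $w(\delta_n(s^{-1})) > -w(s) - n$ for $n \geq 1$,
i.e. $(s^{-1}, -w(s))$ is good. So $(c, w(c))$ is good for every
non-zero $c \in R$.

The ideal $R\beta_i$ is proper because $L_i$ is not invertible. Let $J$
be a strictly larger left ideal. For $c \in J$ both $\beta_ic$ and
$c\beta_i$ are in $J$. Since $\Q \subset R$, the ideal $J$ is stable
under all $\delta_n$. By $(*)$ there is a non-zero $c \in J$ with
$\ov c \in \Gamma[X_2]$, say $\ov c = \gamma X_2^n + \ldots$ where
$\gamma \neq 0$ and $n$ is the degree in $X_2$. Then the leading form
of $\delta_nc \in J$ is $\omega^n\gamma \in \Gamma$. So $J$ contains a
unit. $\Box$

\noindent\textbf{Remark 1.} The lemma depends on two inequalities for
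the ratio $\theta = w(x_l)/w(p)$. The defect is positive if
$\theta < 1/2$, and the factorials are harmless if $\theta > 1/(p-1)$.
We took $\theta = 1/3$. $\Box$

\noindent\textbf{Lemma on approximation.} Let $\Omega$ be a chart and
let $B$ be a dense subring of the matrix ring $M_N(\Omega)$. Then there
are $b_1, \ldots, b_8 \in B$ which satisfy the hypotheses of Lemma on
independence for $\RR = M_N(R) \subset M_N(K)$.

\noindent\textbf{Proof.} Choose $x, y, e \in B$ which are congruent
modulo $M_N(\m^2)$ to
$$\diag(x_1, 1, \ldots, 1), \qquad \diag(x_2, 0, \ldots, 0), \qquad
\diag(1, 0, \ldots, 0),$$
and put $b_i = x + iy + i^2pe$. The lower right block of $b_i$ of size
$N - 1$ is the identity modulo $\m$. The two off-diagonal blocks have
entries in $\m^2$. Block elimination gives
$$b_i = U_id_iV_i, \qquad d_i = \diag(\beta_i, 1, \ldots, 1), \qquad
U_i, V_i \in 1 + M_N(\m),$$
where $\beta_i \equiv x_1 + ix_2$ modulo $\m^2 + p\Omega$. In
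particular $b_i$ is invertible over $K$.

The module $\RR/\RR b_i \cong \RR/\RR d_i$ is the module of columns of
height $N$ with entries in $R/R\beta_i$. By (a) it is simple, which is
(1). By (b) the matrix $d_i$, and hence $b_i$, acts injectively on
$\RR/\RR b_l$ when $l \neq i$, which is (2).

Let $i, l, m$ be pairwise different. Interpolation of the quadratic
polynomial $x + ty + t^2pe$ gives
$$b_l = \lambda b_i + \mu b_m + (l - i)(l - m)pe, \qquad
\lambda, \mu \in \Q.$$
So if $b_l \in b_i\RR + \RR b_m$, then $e \in b_i\RR + \RR b_m$, and
$U_i^{-1}eV_m^{-1} \in d_i\RR + \RR d_m$. The upper left entry of this
matrix lies both in $1 + \m$ and in $\beta_iR + R\beta_m$, contrary to
(c). This proves (3). $\Box$

It remains to find charts. The first step is to correct lifts of
central elements until their defect cannot be improved. An element of a
ring is {\em central modulo $p^n$} if its commutators with all elements
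of that ring are divisible by $p^n$. We will use the following
observation several times.

$(**)$ If $p$ is not a zero divisor and $s$ is central modulo $p$, then
$s^{p^n}$ is central modulo $p^n$.

Indeed, left and right multiplication by $s$ are commuting operators
which are congruent modulo $p$, so their $p^n$-th powers are congruent
modulo $p^n$.

\noindent\textbf{Lemma on defect.} Let $D$ be a skew field with a
valuation $v : D^* \to \Z$ such that $v(p) = 1$, and let $O_D$ be its
valuation ring. Suppose that the skew field $\Delta = O_D/pO_D$ is
finite-dimensional over its center $F$. Then one of the following
holds.

(i) $D$ is finite-dimensional over its center, and $D$ is commutative
if $\Delta$ is.

(ii) For some $j \geq 1$ every element of $F$ has a lift to $O_D$ which
is central modulo $p^j$, and two such lifts $\xi, \eta$ satisfy
$[\xi, \eta] = p^j\tau$, where $\tau$ is a unit of $O_D$.

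\noindent\textbf{Proof.} Suppose that every element of $F$ has a lift
which is central modulo $p^n$; this is true for $n = 1$. For such a
lift $\xi$ the operator $p^{-n}\ad_\xi$ induces a derivation of
$\Delta$. If for some $\xi$ this derivation is non-zero on $F$, we have
(ii) with $j = n$. Otherwise each of these derivations is $F$-linear,
and so it is inner by the Skolem--Noether theorem. If $u \in O_D$ lifts
an element which induces it, then $\xi - p^nu$ has the same residue as
$\xi$ and is central modulo $p^{n+1}$.

Assume that this continues for all $n$, and let $r = [\Delta : F]$. Then
each ring $O_D/p^nO_D$ is spanned over its center by $r$ lifts of a
basis of $\Delta$. So it satisfies the standard identity of degree
$r + 1$. The same identity holds in $O_D$ and in $D$. By Kaplansky's
theorem $D$ is finite-dimensional over its center, and for $r = 1$ the
identity is commutativity. $\Box$

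Call $A$ a {\em $p$-model} if $A$ is an Ore domain of characteristic
zero, $\bigcap_n p^nA = 0$, and $\ov A = A/pA$ is a finitely generated
ring which is a PI domain. From here on a bar denotes reduction modulo
$p$. The order of divisibility by $p$ extends to a valuation $v$ on
$Q(A)$. Its valuation ring $O$ consists of the fractions $s^{-1}a$ with
$a \in A$ and $s \in A \setminus pA$, and $O/pO = Q(\ov A)$.

Let $Y$ be the center of $\ov A$. By the theorems of Posner,
Artin--Procesi and Artin--Tate, $Q(\ov A)$ is obtained by inverting the
non-zero elements of $Y$, and for a suitable non-zero $f \in Y$ the ring
$\ov A_f$ is a finite module over the finitely generated ring $Y_f$.

Let $D$ be a skew subfield of $Q(A)$ and $O_D = D \cap O$. Then
$\Delta = O_D/pO_D$ is a skew subfield of $Q(\ov A)$. So it is PI, and
therefore finite-dimensional over its center $F$. The field $F$ is
finitely generated, because $F$ and $Y$ generate a finite extension of
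$Q(Y)$. Hence there are a finitely generated regular ring $C_0$ with
$Q(C_0) = F$ and an Azumaya $C_0$-algebra $\Lambda \subset \Delta$ with
$F\Lambda = \Delta$.

\noindent\textbf{Lemma on localization.} In this situation every finite
subset of $O_D$ is contained in a subring $B \subset O_D$ such that
$B \cap pO_D = pB$ and $B/pB = C\Lambda$, where $C$ is the
semilocalization of $C_0$ at a finite non-empty set of maximal ideals.

\noindent\textbf{Proof.} Add to the finite set some lifts of ring
generators of $\Lambda$, and write its elements as fractions $s^{-1}a$
with $s \in A \setminus pA$. Choose $f$ so that all these $\ov s$ are
invertible in $\ov A_f$. Then $\Lambda \subset \ov A_f$. The ring
$E = Y_fC_0$ is a finitely generated commutative domain which is finite
over $Y_f$. Every non-zero element of $E$ divides a non-zero element of
$Y$. So, by generic normality and generic flatness, we can replace $f$
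by a multiple and assume that $E$ is normal and flat over $C_0$.

Let $\pp$ be a maximal ideal of $Y_f$, and let $\ov A_\pp$ and $E_\pp$
be the corresponding localizations of $\ov A_f$ and $E$. Let $A_\pp$ be
the set of $c \in O$ with the following property: for every $n$ there
is an $s \in A$ such that $\ov s \in Y \setminus \pp$ and
$sc \in A + p^nO$. By $(**)$ we can always take $s$ central modulo
$p^n$ in $O$. It follows that $A_\pp$ is a subring of $O$. It is closed
in $O$, it contains $A$ and the inverses of all the elements $s$ above,
and $A_\pp \cap pO = pA_\pp$ because $A \cap pO = pA$. Thus
$A_\pp/pA_\pp = \ov A_\pp$. By the geometric series, an element of
$A_\pp$ is invertible in $A_\pp$ if its residue is invertible in
$\ov A_\pp$. In particular $A_\pp$ contains our finite set.

Put $B = D \cap A_\pp$. Then $B \cap pO_D = pB$ and
$\Lambda \subset \ov B \subset \Delta \cap \ov A_\pp$. The ring $E_\pp$
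has finitely many maximal ideals. Their residue fields are finite, so
they contract to maximal ideals of $C_0$. Let $C$ be the
semilocalization of $C_0$ at these ideals. The denominators of $C$ are
units of $E_\pp$, so their lifts to $B$ are invertible in $A_\pp$ and
hence in $B$. Therefore $C\Lambda \subset \ov B$.

An element of $F \cap \ov A_\pp$ is integral over $Y_\pp$ and belongs to
$Q(E)$. Since $E$ is normal, it lies in $E_\pp$. But $E_\pp$ is
faithfully flat over $C$, so $F \cap E_\pp = C$. Thus the centralizer
$F \cap \ov B$ of $C\Lambda$ in $\ov B$ is $C$. Any $C$-algebra which
contains an Azumaya $C$-algebra is the tensor product of that algebra
and its centralizer. Hence $\ov B = C\Lambda$. $\Box$

\noindent\textbf{Theorem 1.} Let $p \geq 11$, let $A$ be a $p$-model,
and let $D$ be a skew subfield of $Q(A)$. Then either $D$ contains a
free group algebra, or $D$ is finite-dimensional over its center. If
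$A/pA$ is commutative, then in the second case $D$ is commutative.

\noindent\textbf{Proof.} We may assume that we are in case (ii) of
Lemma on defect. Choose lifts $c_1, \ldots, c_r \in O_D$ of ring
generators of $C_0$ which are central modulo $p^j$. Take $B$ from Lemma
on localization so that it contains
$c_1, \ldots, c_r, \xi, \eta, \tau, \tau^{-1}$. Since
$B \cap p^jO_D = p^jB$, the elements $c_1, \ldots, c_r, \xi, \eta$ are
central modulo $p^j$ in $B$ as well.

Let $\n$ be a maximal ideal of $C$, let
$\widehat C \cong \F_q[[x_1, \ldots, x_d]]$ be the $\n$-adic completion
of $C$, and let $\mathfrak M$ be the preimage of $\n\ov B$ in $B$. Denote
by $\widetilde B$ the $\mathfrak M$-adic completion of $B$. It is a
profinite ring. We claim that $\widetilde B$ is a matrix ring over a
chart.

The ring $B/p^nB$ is Noetherian. By $(**)$ its $\mathfrak M$-adic
topology is also defined by an ideal with central generators, namely
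the $p^n$-th powers of lifts of generators of $\n$. Such an ideal has
the Artin--Rees property, so the sequences
$$0 \longrightarrow B/p^{n-1}B \stackrel{p}{\longrightarrow} B/p^nB
\longrightarrow \ov B \longrightarrow 0$$
remain exact after completion. Passing to the limit over $n$, we see
that $p$ is not a zero divisor in $\widetilde B$ and that
$\widetilde B/p\widetilde B = \widehat C \otimes_C \ov B$. This is an
Azumaya algebra over a complete local ring with finite residue field,
so it is $M_N(\widehat C)$ for some $N$. Lifting the matrix units gives
$\widetilde B = M_N(\Omega)$, where $\Omega$ is a profinite local ring
with $\Omega/p\Omega = \widehat C$. Its maximal ideal $\m$ is generated
as a right ideal by $p$ and lifts of the $x_l$. So the powers of $\m$
are open, and $\Omega$ is $\m$-adically complete.

By density, the images of $c_1, \ldots, c_r, \xi, \eta$ are central
modulo $p^j$ in $M_N(\Omega)$. So modulo $p^j$ they are scalar matrices
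with entries in the center of $\Omega/p^j\Omega$. The image of this
center in $\widehat C$ is compact and contains the dense subring $C_0$,
so it is all of $\widehat C$. Hence $\Omega/p^j\Omega$ is commutative.
Let $\xi_0, \eta_0 \in \Omega$ be scalars which are congruent to
$\xi, \eta$ modulo $p^j$. Then $[\xi_0, \eta_0] \equiv [\xi, \eta] =
p^j\tau$ modulo $p^{2j}$. So $[\xi_0, \eta_0]$ is $p^j$ times a unit,
and $\Omega$ is a chart.

Now choose $b_1, \ldots, b_8 \in B$ whose images in $M_N(\Omega)$ are as
in Lemma on approximation, and let $g, h \in D$ be the two products from
Lemma on independence. We have to compare relations in $D$ with
relations in $M_N(K)$. Let $\widehat B$ be the $p$-adic completion of
$B$. It is a subring of the completion $\widehat D$ of $D$, and it is a
Noetherian domain because $\ov B$ is. So $g$ and $h$ belong to the skew
subfield $Q(\widehat B)$ of $\widehat D$.

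Every non-zero element of $\ov B$ divides a non-zero element of $C$ on
either side, so it is not a zero divisor in $M_N(\widehat C)$.
Therefore the natural map $\widehat B \to M_N(\Omega)$ sends non-zero
elements to non-zero-divisors. These are invertible over $Q(\Omega)$,
and the map extends to a homomorphism $Q(\widehat B) \to M_N(K)$. By
Lemma on independence the images of the reduced words in
$g^{\pm1}, h^{\pm1}$ are linearly independent over $\Q$. So the same is
true for the words themselves, and Lemma on center finishes the
proof. $\Box$

\noindent\textbf{Remark 2.} It matters that we reduce modulo $p$
itself. Let $\zeta$ be a primitive $p$-th root of unity. The
$\Z[\zeta]$-algebra with the relation $xy = \zeta yx$ becomes
commutative modulo $1 - \zeta$. It is not commutative, and its skew
field of fractions is finite-dimensional over the center. Here the two
inequalities from Remark 1 cannot be satisfied together. $\Box$

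Theorem 1 implies MC for the skew fields in question. Indeed, let $D$ be
generated over $Z(D)$ by a finite set, and let $D_0$ be the skew field
generated by this set over $\Q$. The center of $D_0$ is central in $D$.
So if $D_0$ is finite-dimensional over its center, then so is $D$. By
Lemma on center, a free group algebra in $D_0$ gives one in $D$.

To pass to an arbitrary ground field we use a theorem of Cassels [C]. It
says that if $k_0$ is a finitely generated field of characteristic zero
and a finite subset of $k_0^*$ is given, then for infinitely many $p$
there is an embedding $k_0 \subset \Q_p$ under which the given elements
become $p$-adic units. The ring $V = k_0 \cap \Z_p$ is then a discrete
valuation ring with uniformizer $p$ and residue field $\F_p$.

\noindent\textbf{Theorem 2.} Let $k$ be a field of characteristic zero,
and let $A$ be a $k$-algebra with an exhaustive filtration
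$A_0 \subset A_1 \subset \ldots$\,. Suppose that $\gr A$ is a finitely
generated commutative $k$-algebra which remains a domain over the
algebraic closure of $k$. Then every non-commutative skew subfield of
$Q(A)$ contains a free group algebra.

\noindent\textbf{Proof.} Let $a_1, \ldots, a_r$ be lifts to $A$ of
homogeneous generators of $\gr A$, and write
$\gr A = k[T_1, \ldots, T_r]/(f_1, \ldots, f_s)$ with homogeneous $f_l$.
Give $a_i$ the weight $\deg T_i$. Each $[a_i, a_l]$, and each
$f_l(a_1, \ldots, a_r)$ with the factors in a fixed order, is a linear
combination of words in the $a_i$ of smaller weight. Take two
non-commuting elements of the given skew subfield $D$ and write them as
fractions. Let $\Theta \subset k$ be a finitely generated ring which
contains the coefficients of all these expressions, and put
$G_\Theta = \Theta[T_1, \ldots, T_r]/(f_1, \ldots, f_s)$.

After inverting one element of $\Theta$ we may assume that $G_\Theta$ is
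a free $\Theta$-module, and that its fibers at all maximal ideals of
$\Theta$ are domains. The latter is possible because the generic fiber
is geometrically integral. Choose $p \geq 11$ and $V \supset \Theta$ in
$k_0 = Q(\Theta)$ by the theorem of Cassels, and put
$G_V = V \otimes_\Theta G_\Theta$.

Let $A_{V,n}$ be the $V$-span of the words of weight at most $n$, and
let $A_V$ be the union of the $A_{V,n}$. Our relations give a surjection
$G_V \to \gr A_V$. It is injective, because its composition with
$\gr A_V \to \gr A$ is. So $A_V$ has a $V$-basis $\{e_\alpha\}$ which
lifts a homogeneous basis of $G_V$. Put
$$A' = \sum_n p^nA_{V,n}.$$
This is a ring with the $V$-basis $\{p^{\deg e_\alpha}e_\alpha\}$, and
$A'/pA' \cong G_V/pG_V$ is a finitely generated commutative domain. The
ring $A'[1/p] = k_0A_V$ is a Noetherian domain, so $A'$ is an Ore
domain. Thus $A'$ is a $p$-model. The skew field $D \cap Q(A')$ is not
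commutative. Apply Theorem 1 to it, and then Lemma on center to
$D$. $\Box$

Theorem 2 applies to the Weyl algebras, to the enveloping algebras of
finite-dimensional Lie algebras, and to the algebras of differential
operators on smooth geometrically connected affine varieties. In each of
their skew fields any two elements either commute or generate a skew
field which contains a free group algebra.

In our last theorem the reduction modulo $p$ need not be commutative.
Recall that the three-dimensional Sklyanin algebra has generators
$x, y, z$ and relations
$$ayz + bzy + cx^2 = azx + bxz + cy^2 = axy + byx + cz^2 = 0,$$
where $abc \neq 0$ and $(3abc)^3 \neq (a^3 + b^3 + c^3)^3$.

\noindent\textbf{Theorem 3.} Let $k$ be a field of characteristic zero
and let $A$ be one of the following:

(a) a quantum affine space over $k$, with generators $x_1, \ldots, x_n$
and relations $x_ix_l = q_{il}x_lx_i$ for $i < l$, where the
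$q_{il} \in k^*$ are arbitrary;

(b) a three-dimensional Sklyanin algebra over $k$;

(c) the Iwasawa algebra $\Z_p[[G]]$ of a uniform pro-$p$ group $G$,
where $p \geq 11$.

\noindent Then every finitely generated skew subfield of $Q(A)$ is
finite-dimensional over its center or contains a free group algebra. In
particular MC holds for all skew subfields of $Q(A)$.

\noindent\textbf{Proof.} In cases (a) and (b), choose a finitely
generated field $k_0$ over which $A$ and the generators of the skew
subfield are defined. Choose $p \geq 11$ and $V \subset k_0$ so that the
parameters are units of $V$; in case (b) we also make
$(3abc)^3 - (a^3 + b^3 + c^3)^3$ a unit. Let $A_V$ be the $V$-algebra
with the same generators and relations. By Theorem 1 it suffices to
check that $A_V$ is a $p$-model.

(a) The ordered monomials form a $V$-basis, and $A_V$ is a Noetherian
domain. The ring $A_V/pA_V$ is a quantum affine space over $\F_p$. So it
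is a domain in which the elements $x_i^{p-1}$ are central, and hence it
is PI.

(b) We use the following results of [ATV1] and [ATV2]. Over a field of
characteristic different from 2 and 3, a Sklyanin algebra is a
Noetherian domain with Hilbert series $(1-t)^{-3}$. It is a finite
module over its center if the automorphism $\sigma$ of the associated
smooth cubic curve has finite order. Since the Hilbert series over $k_0$
and over $\F_p$ coincide, $A_V$ is a free $V$-module. So it is an Ore
domain with $\bigcap_n p^nA_V = 0$. Over $\F_p$ the map $\sigma$ is an
automorphism of a curve of genus one over a finite field, so it has
finite order. Therefore $A_V/pA_V$ is a PI domain.

(c) Let $L_G$ be the $\Z_p$-Lie algebra of $G$; see [DDMS] for this and
for the other facts on $G$ which we use. Since
$[L_G, L_G] \subset pL_G$, the lattice $L = p^{-1}L_G$ is also a Lie
algebra. Let $A'$ be the $p$-adic completion of the enveloping algebra
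$U(L)$. Then $A'/pA' = U(L/pL)$ is a finitely generated domain. It is
finite over its center, as is the enveloping algebra of any
finite-dimensional Lie algebra in characteristic $p$. So $A'$ is a
Noetherian domain and a $p$-model.

By the Campbell--Hausdorff formula, the exponential series defines a
continuous homomorphism $G \to 1 + pA'$. It extends to $\Z_p[[G]]$. Let
$g_1, \ldots, g_d$ be a minimal set of topological generators of $G$.
Every element of $\Z_p[[G]]$ is a series in the ordered monomials in the
$g_i - 1$. The residues of the elements $(g_i - 1)/p \in A'$ form a basis
of $L/pL$. So the Poincar\'e--Birkhoff--Witt theorem shows that
$\Z_p[[G]] \to A'$ is injective. Hence
$Q(\Z_p[[G]]) \subset Q(A')$, and Theorem 1 applies. $\Box$

Our proof needs the reduction to be a domain, because this is what
provides the valuation. We expect that this restriction is not essential
in Theorem 2.

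\noindent\textbf{Conjecture.} Theorem 2 remains true for any filtered
domain $A$ over a field of characteristic zero such that $\gr A$ is
commutative and finitely generated, even if $\gr A$ has zero divisors.

\begin{center}
{\bf References}
\end{center}

[ATV1] Artin, M.; Tate, J.; Van den Bergh, M. Some algebras associated
to automorphisms of elliptic curves. The Grothendieck Festschrift,
Vol. I, 33--85, Birkh\"auser, Boston, 1990.

[ATV2] Artin, M.; Tate, J.; Van den Bergh, M. Modules over regular
algebras of dimension 3. Invent. Math. 106 (1991), 335--388.

[AVV] Asensio, M. J.; Van den Bergh, M.; Van Oystaeyen, F. A new
algebraic approach to microlocalization of filtered rings. Trans. Amer.
Math. Soc. 316 (1989), 537--553.

[AW] Ardakov, K.; Wadsley, S. On irreducible representations of compact
$p$-adic analytic groups. Ann. of Math. (2) 178 (2013), 453--557.

[BB] Bavula, V. V.; Blacher, N. On minimal noncommutative rings.
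arXiv:2608.09370.

[BG] Bell, J. P.; Gon\c{c}alves, J. Z. Free algebras and free groups in
Ore extensions and free group algebras in division rings. J. Algebra 455
(2016), 235--250.

[BK] Belov-Kanel, A.; Kontsevich, M. The Jacobian conjecture is stably
equivalent to the Dixmier conjecture. Mosc. Math. J. 7 (2007),
209--218.

[BR1] Bell, J. P.; Rogalski, D. Free subalgebras of quotient rings of
Ore extensions. Algebra Number Theory 6 (2012), 1349--1367.

[BR2] Bell, J. P.; Rogalski, D. Free subalgebras of division algebras
over uncountable fields. Math. Z. 277 (2014), 591--609.

[C] Cassels, J. W. S. An embedding theorem for fields. Bull. Austral.
Math. Soc. 14 (1976), 193--198.

[DDMS] Dixon, J. D.; du Sautoy, M. P. F.; Mann, A.; Segal, D. Analytic
pro-$p$ groups. Second edition. Cambridge University Press, 1999.

[GS] Gon\c{c}alves, J. Z.; Shirvani, M. On free group algebras in
division rings with uncountable center. Proc. Amer. Math. Soc. 124
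(1996), 685--687.

[L] Lichtman, A. I. Free subalgebras in division rings generated by
universal enveloping algebras. Algebra Colloq. 6 (1999), 145--153.

[M1] Makar-Limanov, L. The skew field of fractions of the Weyl algebra
contains a free noncommutative subalgebra. Comm. Algebra 11 (1983),
2003--2006.

[M2] Makar-Limanov, L. On free subobjects of skew fields. Methods in
ring theory (Antwerp, 1983), 281--285, Reidel, Dordrecht, 1984.

[M3] Makar-Limanov, L. A conjecture of Bavula on homomorphisms of the
Weyl algebra. arXiv preprint, April 2010.

[MM] Makar-Limanov, L.; Malcolmson, P. Free subalgebras of enveloping
fields. Proc. Amer. Math. Soc. 111 (1991), 315--322.

[MR] McConnell, J. C.; Robson, J. C. Noncommutative Noetherian rings.
Revised edition. American Mathematical Society, Providence, RI, 2001.

[O] OpenAI. A counterexample to Kurosh's division-ring problem.
Preprint, September 2026, github.com/openai/math.

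[S] S\'anchez, J. Free group algebras in division rings with
valuation II. Canad. J. Math. 72 (2020), 1463--1504.

[Sm] Smoktunowicz, A. Makar-Limanov's conjecture on free subalgebras.
Adv. Math. 222 (2009), 2107--2116.

\end{document}
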